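\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{convention}{Convention}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathbf k}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ca}{\mathscr C}
\newcommand{\U}{\mathsf U}
\newcommand{\rE}{\mathsf E}
\newcommand{\rs}{\mathsf s}
\newcommand{\rW}{\mathcal W}
\newcommand{\sL}{\mathsf L}
\newcommand{\sA}{\mathsf A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\de}{\mathfrak d}
\newcommand{\oo}{\mathfrak o}
\newcommand{\rr}{\mathbf r}
\newcommand{\bp}{\mathbf p}
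\newcommand{\bx}{\mathbf x}
\newcommand{\ba}{\boldsymbol\alpha}
\newcommand{\tp}{\widetilde p}
\newcommand{\hd}{\mathbin{\nabla}}
\newcommand{\Runiv}{R^{\mathrm{univ}}}
\newcommand{\Rnorm}{R^{\mathrm{norm}}}
\DeclareMathOperator{\aw}{aw}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\zero}{zero}

\title[Centers of blocks and self-extensions]{Centers of blocks and self-extensions of simple modules over quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U_q'(\g)$ be a quantum affine algebra of arbitrary type. The blocks of its Hernandez--Leclerc category are labelled by a simply-laced root lattice. We show that the center of every block is a ring of formal functions on countably many copies of the corresponding Cartan subalgebra. We then determine the universal deformation ring of every real simple module. In particular, the dimension of its space of self-extensions is the number of its prime factors. This proves the conjecture of Chari, Moura and Young for all real modules. We also prove one implication of that conjecture for all simple modules. The main step is to place an arbitrary real module, not assumed to be a cluster monomial, in a commuting family with exchange relations.
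\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $U_q'(\g)$ be a quantum affine algebra, let $\Ca_\g$ be its category of finite-dimensional integrable modules, and let $\Ca_\g^0$ be the Hernandez--Leclerc subcategory \cite{HL10}. These categories are not semisimple, and a basic problem is to understand how their simple objects are glued together.

The first layer of this problem is the block decomposition. For untwisted types it was found by Etingof and Moura \cite{EM03} and by Chari and Moura \cite{CM05}. Kashiwara, Kim, Oh and Park \cite{KKOP22} treated all types. They showed that the blocks $\Ca^0_{\g,\beta}$ of $\Ca_\g^0$ are labelled by the elements $\beta$ of the root lattice $\rW_0$ of a simply-laced Lie algebra $\g_{\mathrm{fin}}$. This describes the idempotents in the center of the category, and it says that certain extension groups vanish. It does not describe the rest of the center or any extension inside a block.

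Extensions inside a block were studied by Chari, Moura and Young \cite{CMY13}, for untwisted types. They conjectured that a simple module $M$ is prime if and only if $\dim\Ext^1(M,M)=1$. They proved this for $\widehat{\mathfrak{sl}}_2$ and verified the equality for a class of prime modules. In general they showed that $\dim\Ext^1(M,M)=1$ forces the Drinfeld polynomial of $M$ to be a power of that of a prime module.

In this paper $\g$ is of \emph{arbitrary} affine type, and we do the following:
\begin{enumerate}
\item[(i)] we compute the center of each block of $\Ca_\g^0$ in terms of the root system;
\item[(ii)] we compute the universal deformation ring of each real simple module, and the Krull dimension of this ring for each simple module.
\end{enumerate}

We now state the results. Each fundamental module $V(\alpha)$ in $\Ca_\g^0$ determines a root $\rs_\alpha\in\rW_0$. Put $\h=\kk\otimes\rW_0$, where $\kk$ is the base field. Let $\cZ$ be the ring of polynomial functions on $\bigoplus_{r\ge1}\h$, completed with respect to the grading in which the coordinates on the $r$-th summand have degree $r$. Then the center of every block is isomorphic to $\cZ$ (Theorem~\ref{thm:center}). An element $f\in\cZ$ acts on
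\[
V(\alpha_1)_{e^{x_1}}\otimes\cdots\otimes V(\alpha_s)_{e^{x_s}}
\qquad\text{by}\qquad
f\Bigl(\sum_kx_k\rs_{\alpha_k},\ \sum_kx_k^2\rs_{\alpha_k},\ \dots\Bigr),
\]
where the $x_k$ are formal parameters. The label $\beta=\sum_k\rs_{\alpha_k}$ of the block is thus the zeroth member of a sequence of power sums, and the other members generate the center.

For a simple module $M$, let $\cR_M$ be its universal deformation ring, whose tangent space is $\Ext^1(M,M)$. We prove that the Krull dimension of $\cR_M$ is the largest number of non-trivial factors in a tensor factorization of $M$ (Theorem~\ref{thm:krull}). Hence $\dim\Ext^1(M,M)=1$ always implies that $M$ is prime. Suppose now that $M\in\Ca_\g^0$ is \emph{real}, i.e., that $M\otimes M$ is simple. Write $M\simeq\bigotimes_jP_j^{\otimes m_j}$ with distinct primes $P_j$. Then we prove (Theorem~\ref{thm:real})
\[
\cR_M\simeq\widehat{\bigotimes}_j\ \kk[[x_1,\dots,x_{m_j}]]^{\mathfrak S_{m_j}},
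\qquad\text{so that}\qquad
\dim\Ext^1(M,M)=\sum_jm_j .
\]

The upper bound for $\Ext^1(M,M)$ comes from exchange relations. Every cluster monomial is a real module \cite{KKOP24}, but the converse is an open conjecture of \cite{HL10}. We avoid that conjecture by constructing, for an arbitrary real module, a commuting family in which it is a monomial and which has binomial exchange relations (Theorem~\ref{thm:seed}). Each exchange relation bounds the order of a pole of a deformed R-matrix, and these bounds are sharp.

Two questions remain open here. We do not decide whether a non-real prime module can have $\dim\Ext^1(M,M)>1$. Also, we do not prove that the family of Theorem~\ref{thm:seed} can be reached from an initial seed by mutations.

Several ideas come from earlier work. That the transcendental part of the universal R-matrix gives central elements is due to \cite{EM03}, and Proposition~\ref{prop:central} is an infinitesimal version of the vanishing argument of \cite{KKOP22}. Self-extensions were related to global Weyl modules in \cite{CMY13}. Proposition~\ref{prop:gen} uses the affine cellular structure of \cite{BN04,Nak15}; see \cite{Fuj22,Nao21} for highest weight structures on subcategories. The construction in Section~\ref{sec:seed} imitates the Bongartz completion \cite{AIR14}. Its Laurent expansions follow \cite{KK19,KKOP24L}, and the use of factoriality goes back to \cite{GLS13}. For recent work relating poles of R-matrices to cluster structures, see \cite{CFM26}.

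The paper is organized as follows. Section~\ref{sec:pre} collects the results that we use. Section~\ref{sec:center} determines the centers. Section~\ref{sec:seed} constructs the commuting families. Section~\ref{sec:def} treats deformation rings, and Section~\ref{sec:proof} contains the proof of the upper bound for real modules.

\section{Preliminaries}\label{sec:pre}

\begin{convention}
We follow the notation of \cite{KKOP22}. The base field $\kk$ is the algebraic closure of $\C(q)$, and $\U=U_q'(\g)$. We write $\zero_{z=1}f$ for the order of vanishing of a rational function $f$ at $z=1$, and $\partial=-z\,\frac{d}{dz}$. Extension groups are taken in $\Ca_\g$.
\end{convention}

\subsection{Simple modules and blocks}
Let $\sigma$ be the set of isomorphism classes of the fundamental modules $V(\varpi_i)_a$, and let $V(\alpha)$ be the module in the class $\alpha$. The fundamental modules in $\Ca_\g^0$ form a subset $\sigma_0$. The simple modules are classified by their affine highest weights $m\in\Z_{\ge0}^{\oplus\sigma}$. We write $M=L(m)$ and $m=\aw M$.

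The dominant extremal weight space of $L(m)$ is a line, and we call its generator the \emph{top vector}. The module $L(m+m')$ occurs exactly once in $L(m)\otimes L(m')$. A non-trivial simple module is \emph{prime} if it is not a tensor product of two non-trivial modules. Every prime module is a spectral parameter shift of an object of $\Ca_\g^0$.

Call $\mu=\alpha_1+\cdots+\alpha_s\in\Z_{\ge0}^{\oplus\sigma_0}$ \emph{null} if the trivial module is a subquotient of $V(\alpha_1)\otimes\cdots\otimes V(\alpha_s)$. Null elements form a monoid, which contains $\alpha+\alpha^*$ for every $\alpha\in\sigma_0$. Here $V(\alpha^*)=V(\alpha)^*$.

\begin{theorem}[{\cite{KKOP22}}]\label{thm:KKOP}
There is a surjection $\rE\colon\Z^{\oplus\sigma_0}\to\rW_0$, $\alpha\mapsto\rs_\alpha$, onto the root lattice of $\g_{\mathrm{fin}}$, with $(\rs_\alpha,\rs_\gamma)=-\Lambda^\infty(V(\alpha),V(\gamma))$ and the following properties.
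\begin{enumerate}
\item[(i)] The blocks of $\Ca_\g^0$ are the subcategories $\Ca^0_{\g,\beta}$ $(\beta\in\rW_0)$ of modules whose composition factors $L(m)$ satisfy $\rE(m)=\beta$. The label $\beta$ is additive under tensor products.
\item[(ii)] The group $\ker\rE$ is generated by the null elements.
\end{enumerate}
\end{theorem}

\subsection{R-matrices}
The facts in this subsection are taken from \cite{AK97,Kas02,KKKO15,KKOP20,KKOP22}.

Let $M$ and $N$ be simple. The universal R-matrix $\Runiv_{M,N_z}$ multiplies the product of the top vectors by a series $a_{M,N}(z)$. The map $\Rnorm_{M,N_z}=a_{M,N}^{-1}\Runiv_{M,N_z}$ is rational, with denominator $d_{M,N}(z)$. Put
\[
c_{M,N}=d_{M,N}/a_{M,N},\qquad \oo(M,N)=\zero_{z=1}d_{M,N}.
\]
The value of $c_{M,N}\Runiv_{M,N_z}$ at $z=1$ is a non-zero morphism $\rr_{M,N}\colon M\otimes N\to N\otimes M$. It is non-zero on the product of the top vectors if and only if $\oo(M,N)=0$.

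The series $a_{M,N}$ is multiplicative in $\aw M$ and in $\aw N$, so $a_{m,m'}$ makes sense for all $m,m'\in\Z^{\oplus\sigma}$. Put $\varphi(z)=\prod_{s\ge0}(1-\tp^{\,s}z)$, where the power $\tp$ of $q$ is the spectral shift of the double dual. For a fundamental module $V$ in $\Ca_\g^0$ and $\alpha\in\sigma_0$ we have
\begin{equation}\label{eq:a}
a_{V(\alpha),V}(z)\in\kk(z)^\times\cdot\prod_b\varphi(bz)^{(\rs_\alpha,\,\mathrm e(V,b))}.
\end{equation}
Here $b$ runs over representatives of $\kk^\times/\tp^{\,\Z}$, including $b=1$. We set $\mathrm e(V,b)=\rs_\gamma$ if $V_{1/b}\simeq V(\gamma)$ with $\gamma\in\sigma_0$, and $\mathrm e(V,b)=0$ otherwise. Formula \eqref{eq:a} restates the definition of $\Lambda^\infty$. Since $\Lambda^\infty$ is symmetric, both $a_{m,y}$ and $a_{y,m}$ are rational when $y\in\ker\rE$.

We use the homomorphism $\Deg$ of \cite{KKOP20}, which equals $2\zero_{z=1}$ on rational functions. Put $\Omega(m,m')=-\Deg a_{m,m'}$. Then
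\begin{align*}
\Lambda(M,N)&=\Deg c_{M,N}=2\oo(M,N)+\Omega(\aw M,\aw N),\\
\de(M,N)&=\tfrac12\bigl(\Lambda(M,N)+\Lambda(N,M)\bigr)=\oo(M,N)+\oo(N,M),
\end{align*}
and the bilinear form $\Omega$ is skew-symmetric. We say that $M$ and $N$ \emph{commute} if $\de(M,N)=0$. In that case $\Lambda(M,N)=\Omega(\aw M,\aw N)$.

The invariant $\Lambda$ is subadditive: $\Lambda(N,S)\le\Lambda(N,X)+\Lambda(N,Y)$ for a simple subquotient $S$ of $X\otimes Y$, and likewise in the first variable. Hence $\de$ is subadditive as well. So is $\oo$, provided that $\aw S=\aw X+\aw Y$.

\begin{theorem}[{\cite{KKKO15,KKOP20}}]\label{thm:KKKO}
Let $L$ be real and let $X$ be simple.
\begin{enumerate}
\item[(i)] The head $L\hd X$ of $L\otimes X$ is simple. It is isomorphic to the image of $\rr_{L,X}$, which is the socle of $X\otimes L$, and $\Hom(L\otimes X,X\otimes L)=\kk\,\rr_{L,X}$. The same holds with $L$ and $X$ interchanged.
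\item[(ii)] The maps $X\mapsto L\hd X$ and $X\mapsto X\hd L$ are injective on isomorphism classes.
\item[(iii)] $L\otimes X$ is simple if and only if $L$ and $X$ commute. A tensor product of pairwise commuting real modules is real.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:generic}
Let $M_1,\dots,M_s$ be simple. Let $w_1,\dots,w_s$ be non-zero elements of an extension field of $\kk$ with $w_t/w_{t'}\notin\kk$ for $t\ne t'$. Then $(M_1)_{w_1}\otimes\cdots\otimes(M_s)_{w_s}$ is absolutely simple.
\end{lemma}

\begin{proof}
By \cite{Kas02}, a product $V_1\otimes\cdots\otimes V_l$ of fundamental modules with $\oo(V_k,V_{k'})=0$ for $k<k'$ is generated by its top vector. In the reversed product, every non-zero submodule contains the top vector. These are polynomial non-vanishing statements in the spectral parameters, so they persist over extension fields.

Each $M_t$ is a quotient of a product of the first kind and a submodule of one of the second kind. The zeros of the denominators lie in $\kk$. Hence the module in question is generated by its top vector, and this vector lies in each non-zero submodule.
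\end{proof}

\subsection{Extremal weight modules}
Let $\lambda=\sum\lambda_i\varpi_i$ be dominant. Let $W(\lambda)$ be the $\U$-module generated by a vector $u_\lambda$ of weight $\lambda$, subject to the condition that $u_\lambda$ is extremal. The module $W(\varpi_i)$ is free over a Laurent polynomial ring $\kk[z_i^{\pm1}]$, and its fibers are the $V(\varpi_i)_a$. So $\widetilde W(\lambda)=\bigotimes_iW(\varpi_i)^{\otimes\lambda_i}$ is free over a ring $\widetilde\cS_\lambda$ of Laurent polynomials. Let $\cS_\lambda\subset\widetilde\cS_\lambda$ be the ring of invariants of $\prod_i\mathfrak S_{\lambda_i}$.

\begin{theorem}[{\cite{Kas02,BN04}, see also \cite{Nak15}}]\label{thm:BN}
The natural map $W(\lambda)\to\widetilde W(\lambda)$ is injective, and its image is stable under $\cS_\lambda$. The $\cS_\lambda$-module $W(\lambda)$ is free, of rank equal to that of $\widetilde W(\lambda)$ over $\widetilde\cS_\lambda$. Moreover $W(\lambda)_\lambda=\cS_\lambda u_\lambda$.
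\end{theorem}

If $\lambda$ has maximal length among the weights of an integrable module, then every vector of weight $\lambda$ is extremal. So $\cS_\lambda$ acts on the $\lambda$-weight space of that module. The maximal ideals of $\cS_\lambda$ correspond to the affine highest weights with underlying weight $\lambda$.

\subsection{Initial seeds}
The following is the part of \cite{KKOP24} that we need, for a sequence adapted to a Q-datum.

\begin{theorem}[{\cite{KKOP24}}]\label{thm:initial}
The fundamental modules in $\Ca_\g^0$ can be enumerated as $(S_k)_{k\in\Z}$, with colors $\imath_k$ in the index set of $\g_{\mathrm{fin}}$, so that the following holds. Let $\ell$ be the number of positive roots of $\g_{\mathrm{fin}}$. Let $k^+$ and $k^-$ be the next and the previous index with the color of $k$.
\begin{enumerate}
\item[(i)] $S_{k+\ell}$ is a dual of $S_k$, and $\oo(S_k,S_l)=0$ for $k\ge l$.
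\item[(ii)] The $L(m)$ with $m$ supported in $[a,b]$ are the simple objects of a monoidal Serre subcategory $\Ca^{[a,b]}$. Its Grothendieck ring is the polynomial ring in $[S_a],\dots,[S_b]$.
\item[(iii)] For $k\in[a,b]$, let $T_k$ be the simple module with affine highest weight $\sum\aw S_l$, the sum being over $l\in[k,b]$ with $\imath_l=\imath_k$. The $T_k$ are real and commute with each other, and $T_k$ commutes with $S_l$ for $l\in[k,b]$.
\item[(iv)] If $k^-\ge a$, there is a simple $T_k^*\in\Ca^{[a,b]}$ which commutes with $T_l$ for $l\ne k$ and satisfies $\de(T_k,T_k^*)=1$. The composition factors of $T_k\otimes T_k^*$ are tensor products of the $T_l$.
\end{enumerate}
\end{theorem}

\section{Centers of the blocks}\label{sec:center}

The \emph{center} of a category is the endomorphism ring of its identity functor. For a sequence $\ba=(\alpha_1,\dots,\alpha_s)$ in $\sigma_0$ we define
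\[
\widehat V(\ba)=V(\alpha_1)_{e^{x_1}}\otimes\cdots\otimes V(\alpha_s)_{e^{x_s}},
\qquad
\bp_r=\sum_{k}x_k^r\,\rs_{\alpha_k}\quad(r\ge1).
\]
Thus $\widehat V(\ba)$ is a free module over $\kk[[x_1,\dots,x_s]]$, and $\bp_r$ is an $\h$-valued polynomial. A \emph{truncation} of $\widehat V(\ba)$ is its quotient by a power of the ideal $(x_1,\dots,x_s)$. It belongs to the block with label $\sum_k\rs_{\alpha_k}$.

\begin{theorem}\label{thm:center}
For each $\beta\in\rW_0$ there is a unique isomorphism from $\cZ$ onto the center of $\Ca^0_{\g,\beta}$ under which $f\in\cZ$ acts as $f(\bp_1,\bp_2,\dots)$ on all truncations in this block.
\end{theorem}

We need two propositions.

\subsection{Truncations generate the category}

\begin{proposition}\label{prop:gen}
Every object of $\Ca_\g^0$ is a subquotient of a finite direct sum of truncations.
\end{proposition}

\begin{proof}
Let $\Pi$ be a finite set of level zero weights which is stable under the Weyl group and contains every weight that is shorter than one of its elements. We argue by induction on $|\Pi|$, for modules $X$ with weights in $\Pi$.

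Let $B$ be the quotient of the modified form of $\U$ by the ideal generated by the idempotents $1_\nu$ with $\nu\notin\Pi$. Choose a dominant $\lambda\in\Pi$ of maximal length, and put $J=B1_\lambda B$ and $\cS=\cS_\lambda$. The vector $1_\lambda\in B1_\lambda$ is extremal, and the weights of $W(\lambda)$ lie in $\Pi$. Hence $B1_\lambda=W(\lambda)$ and $1_\lambda B1_\lambda=\cS$. Applying the anti-involution $e_i\leftrightarrow f_i$, we see that $1_\lambda B$ is free over $\cS$ of the same rank as $B1_\lambda$. Thus
\[
\mathcal J=B1_\lambda\otimes_{\cS}1_\lambda B
\]
is a free $\cS$-module of finite rank which maps onto $J$.

Consider the action map $\mathcal J\to\mathcal E=\End_{\widetilde\cS_\lambda}(\widetilde W(\lambda))$. Over the fraction field of $\widetilde\cS_\lambda$ it is surjective by Lemma~\ref{lem:generic}, hence bijective by Theorem~\ref{thm:BN}. So the action map is injective.

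Let $\mathfrak a\subset\cS$ be the annihilator of $X_\lambda$. It has finite codimension, and $\mathfrak a\mathcal J$ acts on $X$ by zero. By the Artin--Rees lemma, $\mathcal J\cap\mathfrak a^t\mathcal E\subset\mathfrak a\mathcal J$ for some $t$. Put $Y=\widetilde W(\lambda)/\mathfrak a^t\widetilde W(\lambda)$. The zeros of $\mathfrak a$ are affine highest weights of composition factors of $X$. So $Y$ is a direct sum of quotients of truncations. With $I=\Ann_BY$ we have
\[
I\cap J\subset\Ann_BX .
\]

Put $I'=J+\Ann_B(X\oplus Y)$. Then $I\cap I'=(I\cap J)+\Ann_B(X\oplus Y)$ annihilates $X$. Since $B/(I\cap I')$ embeds in $\End_\kk(Y)\oplus B/I'$, the module $X$ is a subquotient of a direct sum of copies of $Y$ and $B/I'$. The module $B/I'$ is finite-dimensional, and its composition factors occur in $X\oplus Y$. So it lies in $\Ca_\g^0$. Its weights avoid the orbit of $\lambda$, and the induction hypothesis applies to it.
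\end{proof}

\subsection{Central elements}

\begin{proposition}\label{prop:central}
Let $Y$ be a finite direct sum of truncations lying in one block. Then every submodule $Y'\subset Y$ is stable under the operators $(\bp_r,\eta)$ for all $r\ge1$ and $\eta\in\h$.
\end{proposition}

\begin{proof}
Let $V=V(\gamma)$ with $\gamma\in\sigma_0$. On a truncation of $\widehat V(\ba)$, the map $\Runiv_{Y,V_z}$ is the product of an invertible rational map and the operator $\prod_ka_{V(\alpha_k),V}(ze^{-x_k})$. Put $\phi_{b,r}=\frac1{r!}\partial^r\log\varphi(bz)\in\kk[[z]]$. By \eqref{eq:a} and Taylor's formula,
\begin{equation}\label{eq:factor}
\Runiv_{Y,V_z}=a_0(z)\,\exp\Bigl(\sum_{b,\ r\ge1}(\bp_r,\mathrm e(V,b))\,\phi_{b,r}\Bigr)\,\rho(z).
\end{equation}
Here $\rho(z)$ is rational and invertible, and the scalar series $a_0(z)$ depends only on the block. The sum is finite, and its coefficients are commuting nilpotent operators.

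The $\phi_{b,r}$ are algebraically independent over $\kk(z)$. Indeed,
\[
\phi_{b,r}(\tp z)-\phi_{b,r}(z)=-\tfrac1{r!}\,\partial^r\log(1-bz)
\]
is rational. By the difference analogue of Ostrowski's theorem \cite[Proposition 3.1]{HS08}, an algebraic relation would make some non-trivial linear combination of these right-hand sides equal to $g(\tp z)-g(z)$ with $g\in\kk(z)$. Such a combination has a pole in $\kk^\times$, and it has at most one pole in each coset of $\tp^{\,\Z}$. But if $g(\tp z)-g(z)$ has a pole in a coset, it has at least two there.

By naturality, $\Runiv_{Y,V_z}$ maps $Y'\otimes V$ into $\kk((z))\otimes V\otimes Y'$. Put $Y''=\rho(\kk(z)\otimes Y'\otimes V)$, and expand the exponential in \eqref{eq:factor} in monomials in the $\phi_{b,r}$. By algebraic independence, every coefficient maps $Y''$ into $\kk(z)\otimes V\otimes Y'$. The constant coefficient shows that these two spaces are equal, since they have the same dimension. The coefficient of $\phi_{1,r}$ then shows that $(\bp_r,\rs_\gamma)$ preserves $Y'$. The $\rs_\gamma$ span $\h$.
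\end{proof}

\subsection{Proof of Theorem~\ref{thm:center}}
By Proposition~\ref{prop:central}, the coordinates of the $\bp_r$ act on every subquotient of a sum of truncations in $\Ca^0_{\g,\beta}$. The graph of a morphism between two such subquotients is again such a subquotient. So these actions commute with all morphisms. By Proposition~\ref{prop:gen} they are defined on the whole block. Elements of large degree act by zero on any given object. We obtain a homomorphism from $\cZ$ to the center, and it is unique.

It is injective. Indeed, given $d$, we can choose $\ba$ with label $\beta$ in which each member of some basis of $\h$ occurs at least $d$ times among the $\rs_{\alpha_k}$. Then $(\bp_1,\dots,\bp_d)$ takes all values in $\h^d$.

For surjectivity, let $\zeta$ be a central element. It acts on each $\widehat V(\ba)$ with label $\beta$, and it commutes with the $x_k$. By Lemma~\ref{lem:generic} it acts by a power series. After clearing denominators, the R-matrices give non-zero morphisms between different orderings of $\ba$. So this series depends only on $m=\sum_k\alpha_k$, and it is symmetric in the variables attached to each $\alpha$. Call it $\zeta_m$. By Proposition~\ref{prop:gen}, the series $\zeta_m$ determine $\zeta$.

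Let $\mu$ be null. The trivial module is a subquotient of the corresponding tensor product, also after a shift by $e^x$. Hence
\begin{equation}\label{eq:compat}
\zeta_{m+\mu}(x_1,\dots,x_s,x,\dots,x)=\zeta_m(x_1,\dots,x_s),
\end{equation}
where the variables attached to $\mu$ are all set equal to $x$.

Fix a degree $d$ and consider the homogeneous components of degree $d$. Call $m$ \emph{large} if all its non-zero coefficients are at least $d$. Let $p_{\alpha,r}$ be the $r$-th power sum of the variables attached to $\alpha$. For large $m$, the component of $\zeta_m$ is a unique polynomial $f_m$ in the $p_{\alpha,r}$ with $\alpha\in\operatorname{supp}m$ and $r\le d$.

By Theorem~\ref{thm:KKOP}(ii), any two elements of $\Z_{\ge0}^{\oplus\sigma_0}$ with label $\beta$ become equal after adding null elements. By adding multiples of elements $\alpha+\alpha^*$ we can make them large, with any prescribed finite set in the support. So \eqref{eq:compat} at $x=0$ shows that the $f_m$ glue to a function $f$ on $(\kk^{\oplus\sigma_0})^d$, which is polynomial on finite-dimensional subspaces. It also shows that $f$ gives the degree $d$ component of every $\zeta_m$.

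For general $x$, equation \eqref{eq:compat} says that $f$ is invariant under translation by $(x\mu,x^2\mu,\dots,x^d\mu)$. Since $\kk$ has characteristic zero, the translations that preserve $f$ form a linear subspace. This subspace therefore contains $\mu$ in each of the $d$ slots. By Theorem~\ref{thm:KKOP}(ii), $f$ factors through $\h^d$. Hence the degree $d$ component of each $\zeta_m$ is $f(\bp_1,\dots,\bp_d)$. Summing over $d$ gives an element of $\cZ$ which maps to $\zeta$. \qed

\section{Real simple modules and exchange relations}\label{sec:seed}

\subsection{Two lemmas}
The first lemma is known; compare \cite[\S4]{KKKO18} and \cite{KKOP20}. We include the argument.

\begin{lemma}\label{lem:head}
Let $L$ be real, let $X$ be simple, and let $S$ run over the factors of a composition series of $L\otimes X$.
\begin{enumerate}
\item[(i)] We have $\Lambda(L,S)\le\Lambda(L,X)$, with equality for exactly one factor, namely $L\hd X$. Likewise $\Lambda(S,L)\le\Lambda(X,L)$, with equality for exactly one factor, namely $X\hd L$.
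\item[(ii)] If $\de(L,X)>0$, then $L\hd X\not\simeq X\hd L$, and $\de(L,S)<\de(L,X)$ for all $S$.
\item[(iii)] If $X\hd L$ commutes with $L$, then $\Lambda(L,L\hd X)-\Lambda(L,X\hd L)=2\de(L,X)$.
\item[(iv)] If a simple module $Y$ commutes with $L$ and $X$, then it commutes with every $S$, and $\Lambda(Y,S)=\Lambda(Y,L)+\Lambda(Y,X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $X'$ be the maximal submodule of $L\otimes X$. Since $\rr_{L,L}$ is a scalar, the value of $c_{L,L}c_{L,X}\Runiv_{L,(L\otimes X)_z}$ at $z=1$ is a non-zero multiple of $1\otimes\rr_{L,X}$. It vanishes on $L\otimes X'$, which gives the strict inequality for the factors of $X'$.

Suppose that its image $L\otimes\operatorname{Im}\rr_{L,X}$ were contained in $X'\otimes L$. By \cite[Lemma 3.10]{KKKO15} there would be a submodule $X_1\subset X$ with $L\otimes X_1\subset X'$ and $\operatorname{Im}\rr_{L,X}\subset X_1\otimes L$. This is impossible for a simple $X$. So the map induced on the head is non-zero, and equality holds there. The second statement is proved in the same way from $X\otimes L$.

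(ii) If head and socle were isomorphic, then $L\otimes X$ would be simple, because the head has multiplicity one. So no factor attains both bounds in (i).

(iii) follows from (i). For (iv), add the subadditivity inequalities for $\Lambda(Y,S)$ and $\Lambda(S,Y)$, and use $\de(Y,S)\ge0$.
\end{proof}

From now on we fix an interval $[a,b]$ of length $n=b-a+1\ge\ell$. Let $K$ be the complexified Grothendieck ring of $\Ca^{[a,b]}$. It is a polynomial ring. All modules in this section lie in $\Ca^{[a,b]}$.

\begin{lemma}\label{lem:div}
Let $L$ be real and let $Y$ be simple. If $[L]$ divides $[Y]$ in $K$, then $Y\simeq L\otimes X$ for a simple module $X$.
\end{lemma}

\begin{proof}
Write $[Y]=[L]\sum_Xc_X[X]$, with distinct simple modules $X$ and $c_X\ne0$. Consider the $X$ for which $\Lambda(L,X)$ is maximal. By Lemma~\ref{lem:head}(i) and Theorem~\ref{thm:KKKO}(ii), their terms $c_X[L\hd X]$ cannot cancel. So $Y\simeq L\hd X$ for one such $X$.

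The same argument on the other side shows that $\Lambda(Y,L)$ is the maximum of $\Lambda(-,L)$ over the sum. In particular $\Lambda(Y,L)\ge\Lambda(X,L)$. By Lemma~\ref{lem:head}(i) we get $Y\simeq X\hd L$. So $L\otimes X$ is simple by Lemma~\ref{lem:head}(ii).
\end{proof}

\subsection{A pairing of lattices}
Let $\sL\subset\Z^{\oplus\sigma_0}$ be the lattice with basis $\aw S_a,\dots,\aw S_b$, and let $\sA=\sL\cap\ker\rE$. Put
\begin{equation}\label{eq:omega}
\omega(x,y)=\tfrac12\Omega(x,y)=-\zero_{z=1}a_{x,y}\in\Z\qquad(x\in\sL,\ y\in\sA).
\end{equation}

\begin{lemma}\label{lem:lattice}
The map $\sA\to\Hom(\sL,\Z)$ given by $\omega$ is injective, and its image is saturated. The orthogonal $\sA^\perp\subset\sL$ is spanned by the $\aw T_k$ with $k^-<a$. It contains $\aw P$ for every simple module $P$ that commutes with all simple modules.
\end{lemma}

\begin{proof}
The $\aw T_k$ form a basis of $\sL$. For $k^-\ge a$ put
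\[
y_k^0=\aw(T_k\hd T_k^*)-\aw(T_k^*\hd T_k)\in\sA .
\]
Lemma~\ref{lem:head}(iii) and (iv) give $\omega(\aw T_l,y^0_k)=\delta_{kl}$.

Since $n\ge\ell$, the map $\rE\colon\sL\to\rW_0$ is onto. So $\sA$ has rank $n-\operatorname{rank}\g_{\mathrm{fin}}$, which is the number of the $y_k^0$. As $\omega$ is integral, the $y_k^0$ form a basis of $\sA$. This proves the first two statements. The last one follows from Lemma~\ref{lem:head}(iv).
\end{proof}

\subsection{The commuting family}

\begin{theorem}\label{thm:seed}
Let $M\in\Ca^{[a,b]}$ be a real simple module. There are pairwise commuting real prime modules $P_1,\dots,P_n$ with the following properties.
\begin{enumerate}
\item[(i)] The $\aw P_j$ form a basis of $\sL$, and the $[P_j]$ are irreducible in $K$. We have $M\simeq\bigotimes_jP_j^{\otimes m_j}$ with $m_j\ge0$, and this is the only factorization of $M$ into primes, up to order.
\item[(ii)] For each $j$, one of the following holds.
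\begin{enumerate}
\item[(a)] $P_j$ commutes with all simple modules in $\Ca^{[a,b]}$.
\item[(b)] There is a simple module $N_j$ commuting with all $P_i$ $(i\ne j)$, and an exact sequence
\[
0\to Q_j^-\to P_j\otimes N_j\to Q_j^+\to0
\]
in which $Q_j^\pm$ are tensor products of the $P_i$. The element $y_j=\aw Q_j^+-\aw Q_j^-\in\sA$ satisfies $\omega(\aw P_i,y_j)=\delta_{ij}$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: a commuting family of full rank.}
We have $\oo(T_k,S_l)=0$ for all $l\in[a,b]$. This follows from Theorem~\ref{thm:initial}(iii) if $l\ge k$, and from Theorem~\ref{thm:initial}(i) and subadditivity if $l<k$. Hence, for every simple $X$,
\begin{equation}\label{eq:T}
\oo(T_k,X)=0,\qquad \aw(T_k\hd X)=\aw T_k+\aw X .
\end{equation}
Let $M'=M^{\otimes t}$ and $T_k'=T_k\hd M'$. For large $t$, every $T_k'$ commutes with $M$ by Lemma~\ref{lem:head}(ii). Then
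\[
\oo(T_k',T_l')\le\oo(T_k,T_l')+\oo(M',T_l')=0,
\]
so the $T_k'$ commute with each other.

They are also real. Put $X=T_k'$, so that $X\otimes M'\simeq M'\otimes X$ is simple. Then $X\otimes X$ is a quotient of $T_k\otimes(M'\otimes X)$ and a submodule of $(X\otimes M')\otimes T_k$. So its head and its socle are both $T_k\hd(M'\otimes X)$. By \eqref{eq:T} this module is $L(2\aw X)$, which has multiplicity one. Hence $X\otimes X$ is simple.

Let $\mathcal M$ be the set of tensor products of copies of $M$ and the $T_k'$. Its members are real simple modules. By \eqref{eq:T}, their affine highest weights generate the group $\sL$. For $x=\aw Y_2-\aw Y_1$ with $Y_1,Y_2\in\mathcal M$, put $\bx^x=[Y_2]/[Y_1]$. This depends only on $x$, and it is multiplicative in $x$. The $\bx^x$ are linearly independent, as one sees by clearing denominators. So they span a copy of the group algebra $\C[\sL]$ in the fraction field of $K$.

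\smallskip
\emph{Step 2: Laurent expansions.}
Suppose that a simple module $X$ commutes with all members of $\mathcal M$. Write $\aw X=\aw Y_2-\aw Y_1$. Then $X\otimes Y_1\simeq Y_2$, so $[X]=\bx^{\aw X}$.

For an arbitrary simple $X$, Lemma~\ref{lem:head}(ii) and subadditivity give $Y\in\mathcal M$ such that all composition factors of $X\otimes Y$ commute with $\mathcal M$. Hence $[X]$ is a combination of the $\bx^x$ with non-negative integer coefficients. We call it the \emph{expansion} of $X$. In particular $K\subset\C[\sL]$.

If $\bx^x\in K$, then Lemma~\ref{lem:div} shows that $\bx^x$ is the class of a tensor factor of a member of $\mathcal M$. All such factors are real and commute with each other.

\smallskip
\emph{Step 3: proof of \textup{(i)}.}
The irreducible factors in $K$ of $[M]$ and of the $[T_k']$ are units of $\C[\sL]$. Up to scalars they are therefore of the form $\bx^x$. By Step 2 they are classes of pairwise commuting real modules $P_j$. The $\aw P_j$ generate $\sL$, and they are independent by unique factorization in $K$. The remaining statements of (i) also follow from unique factorization.

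\smallskip
\emph{Step 4: the first alternative in \textup{(ii)}.}
Fix $j$. Let $H$ be the group of Laurent monomials in the $[P_i]$ with $i\ne j$, and let $K_j$ be the ring obtained from $K$ by inverting $H$. Let $\mathcal N$ be the set of simple modules that commute with all $P_i$, $i\ne j$. As in Step 2, $K_j$ is spanned by the elements $h[N]$ with $h\in H$ and $N\in\mathcal N$.

Suppose that every $N\in\mathcal N$ commutes with $P_j$. Then each such $[N]$ is a monomial in the $[P_i]$ with non-negative exponents. So no expansion contains a negative power of $[P_j]$.

Let $X$ be simple. By positivity, the expansion of $P_j\hd X$ is a part of that of $[P_j][X]$. So all its terms contain $[P_j]$ to a positive power. Hence $[P_j]$ divides $[P_j\hd X]$ in $K_j$, and therefore in $K$. By Lemma~\ref{lem:div}, $P_j\hd X\simeq P_j\otimes X'$ for a simple $X'$. Theorem~\ref{thm:KKKO}(ii) gives $X'\simeq X$. So (a) holds.

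\smallskip
\emph{Step 5: the second alternative.}
Now suppose that some $N_0\in\mathcal N$ does not commute with $P_j$. By Step 2 its expansion has at least two distinct monomials.

For $N\in\mathcal N$, the expansion is read off from the composition factors of $N\otimes P_j^{\otimes t}$ with $t$ large. They lie in one block. By Lemma~\ref{lem:head}(iv), the function $\Omega(\aw P_i,-)$ is constant on their affine highest weights for each $i\ne j$. So any two exponents in the expansion differ by an element of
\[
\{y\in\sA\mid\omega(\aw P_i,y)=0\text{ for }i\ne j\}.
\]
This group is non-zero because of $N_0$. By Lemma~\ref{lem:lattice} it is generated by an element $y_j$ with $\omega(\aw P_i,y_j)=\delta_{ij}$. The coefficient of $\aw P_j$ in $y_j$ is $\omega(y_j,y_j)=0$. Hence $\mathbf y=\bx^{y_j}$ lies in $H$. Each $N\in\mathcal N$ thus satisfies
\begin{equation}\label{eq:F}
[N]=h\,[P_j]^{-s}F_N(\mathbf y),\qquad h\in H,\quad s\in\Z,\quad F_N\in\Z_{\ge0}[\mathbf y],\quad F_N(0)\neq0 .
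\end{equation}

Tensoring $N$ with the $P_i$ $(i\ne j)$ keeps it in $\mathcal N$ and changes only $h$. We may therefore assume that no monomial of $hF_N(\mathbf y)$ has a negative exponent. If $s\le0$, then $[N]$ is a sum of $F_N(1)$ classes of simple modules, so $F_N=1$. Hence $s\ge1$ for $N_0$.

It follows that the prime element $[P_j]$ of $K_j$ divides $F_{N_0}(\mathbf y)$. So it divides $\mathbf y-\xi$ for some $\xi\in\C^\times$. Write $(\mathbf y-\xi)/[P_j]\in K_j$ as a combination of elements $h[N]$, and keep the terms in which $[P_j]$ has exponent $-1$. We find that $\mathbf y-\xi$ lies in the ideal of $\C[H]$ generated by the $F_N$ with $s=1$.

When $s=1$, the composition factors of $P_j\otimes N$ are the terms of $hF_N(\mathbf y)$. By Lemma~\ref{lem:head}(i), the head is the term of highest degree in $\mathbf y$, the socle is the term of lowest degree, and both have coefficient $1$. Given two such modules $N$, we can tensor them with the $P_i$ $(i\neq j)$ so that the heads $P_j\hd N$ agree. They are then isomorphic, by Theorem~\ref{thm:KKKO}(ii).

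So all $N$ with $s=1$ have the same polynomial $F_N$, and it divides $\mathbf y-\xi$. It is not constant, because $[P_j]$ is not invertible in $K_j$. Hence $F_N=1+\mathbf y$, and this gives (b).
\end{proof}

\section{Deformations of simple modules}\label{sec:def}

Let $M=L(m)$ be a simple module in $\Ca_\g$, with dominant extremal weight $\lambda$. Let $A$ be a local Artin $\kk$-algebra with residue field $\kk$. A \emph{deformation} of $M$ over $A$ is an object $\widetilde M$ of $\Ca_\g$ with a commuting action of $A$, such that $\widetilde M$ is $A$-free and $\widetilde M\otimes_A\kk\simeq M$. Deformations over $\kk[\epsilon]/(\epsilon^2)$ are classified by $\Ext^1(M,M)$.

Let $\widehat\cS_m$ be the completion of $\cS_\lambda$ at the point $m$. Write the spectral parameters near $\alpha$ as $e^{x_{\alpha,k}}$ times their values at $m$, for $1\le k\le m(\alpha)$. Then $\widehat\cS_m$ is the ring of power series in the $x_{\alpha,k}$ that are symmetric for each $\alpha$. The power sums $p_{\alpha,r}=\sum_kx_{\alpha,k}^r$ with $1\le r\le m(\alpha)$ are coordinates on it. Those with $r>m(\alpha)$ lie in the square of the maximal ideal.

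\begin{lemma}\label{lem:def}
The deformations of $M$ are pro-represented by a quotient $\cR_M$ of $\widehat\cS_m$.
\end{lemma}

\begin{proof}
The weight space $\widetilde M_\lambda$ is free of rank one over $A$, so $\cS_\lambda$ acts on it through a homomorphism $\pi\colon\widehat\cS_m\to A$. By Nakayama's lemma, $\widetilde M$ is a quotient of $W(\lambda)\otimes_\pi A$.

All composition factors of $\widetilde M$ are isomorphic to $M$. So $\widetilde M$ is the quotient by the largest submodule in which the weight $\lambda$ does not occur. Thus $\pi$ determines $\widetilde M$. In particular $\Ext^1(M,M)$ embeds in the tangent space of $\widehat\cS_m$. Since $\End(M)=\kk$, Schlessinger's criterion gives a universal ring, and $\widehat\cS_m$ maps onto it.
\end{proof}

\begin{theorem}\label{thm:krull}
For every simple module $M$, the Krull dimension of $\cR_M$ is the largest $s$ such that $M$ is a tensor product of $s$ non-trivial modules.
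\end{theorem}

\begin{proof}
A factorization $M\simeq M_1\otimes\cdots\otimes M_s$ gives the deformation $\bigotimes_t(M_t)_{e^{x_t}}$. The resulting map $\cR_M\to\kk[[x_1,\dots,x_s]]$ is finite, because the $x_t$ are integral over $\widehat\cS_m$. So $\dim\cR_M\ge s$.

Conversely, take a quotient of $\cR_M$ which is a domain of maximal dimension. Adjoin the $x_{\alpha,k}$ to obtain a finite extension $\cR'$ which is again a complete local domain. Let $x_1,\dots,x_s$ be the distinct values of the $x_{\alpha,k}$ in $\cR'$. They generate $\cR'$ topologically, so $\dim\cR_M\le s$. They also determine a decomposition $m=m^{(1)}+\cdots+m^{(s)}$ with non-zero parts.

By Burnside's theorem and Nakayama's lemma, $\cR_M\otimes\U$ maps onto the endomorphism ring of the universal deformation. So the fiber of this deformation over the fraction field of $\cR'$ is simple. The module $\bigotimes_tL(m^{(t)})_{e^{x_t}}$ is simple by Lemma~\ref{lem:generic}, and $\cS_\lambda$ acts on its top vector by the same character. So the two modules are isomorphic. Hence $\dim M=\prod_t\dim L(m^{(t)})$, and therefore $M\simeq\bigotimes_tL(m^{(t)})$.
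\end{proof}

For real modules the ring $\cR_M$ is regular. We postpone the proof to Section~\ref{sec:proof}.

\begin{theorem}\label{thm:real}
Let $M\in\Ca_\g^0$ be a real simple module, and write $M\simeq\bigotimes_jP_j^{\otimes m_j}$ with distinct primes $P_j$. Then the deformation $\bigotimes_j\bigotimes_{k=1}^{m_j}(P_j)_{e^{x_{j,k}}}$ induces an isomorphism
\[
\cR_M\simeq\kk[[x_{j,k}]]^{\prod_j\mathfrak S_{m_j}} .
\]
In particular, $\dim\Ext^1(M,M)=\sum_jm_j$.
\end{theorem}

\begin{corollary}
Let $M$ be a simple module in $\Ca_\g$.
\begin{enumerate}
\item[(i)] If $\dim\Ext^1(M,M)=1$, then $M$ is prime.
\item[(ii)] If $M$ is real and prime, then $\dim\Ext^1(M,M)=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
The trivial module has no self-extensions, by Lemma~\ref{lem:def}. So (i) follows from Theorem~\ref{thm:krull}, since $\dim\cR_M\le\dim\Ext^1(M,M)$. For (ii), shift $M$ into $\Ca_\g^0$ and apply Theorem~\ref{thm:real}.
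\end{proof}

Combining Theorems~\ref{thm:center} and \ref{thm:real} links deformations to the root system. The center acts on the universal deformation of $M$ through $\bp_r=\sum_{j,k}x_{j,k}^r\,\rE(\aw P_j)$. This gives the following.

\begin{corollary}
Let $M\in\Ca_\g^0$ be real. The center of its block maps onto $\cR_M$ if and only if the vectors $\rE(\aw P_j)\in\rW_0$ of its distinct prime factors are linearly independent.
\end{corollary}

\section{Proof of Theorem~\ref{thm:real}}\label{sec:proof}

\subsection{Strategy of the proof}
Choose $[a,b]$ of length at least $\ell$, containing the support of $m=\aw M$, and such that $k^-\ge a$ for every $k$ in that support. Let $P_1,\dots,P_n$ be as in Theorem~\ref{thm:seed}. We now allow $m_j=0$.

The deformation in Theorem~\ref{thm:real} gives a map $\cR_M\to\kk[[x_{j,k}]]$ with
\[
p_{\alpha,r}\longmapsto\sum_j(\aw P_j)(\alpha)\sum_kx_{j,k}^r .
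\]
The $\aw P_j$ are linearly independent, so the image is the whole ring of symmetric power series. This ring is regular of dimension $\sum_jm_j$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\dim\Ext^1(M,M)\le\sum_jm_j .
\end{equation}

Let $A=\kk[\epsilon]/(\epsilon^2)$, and let $\widetilde M$ be a deformation over $A$, with associated homomorphism $\pi$. Write $\pi(p_{\alpha,r})=\epsilon\,c_{\alpha,r}$, and put
\[
c_r=\sum_\alpha c_{\alpha,r}\,\alpha\in\kk\otimes\sL\qquad(r\ge1).
\]
The $c_r$ are supported on $\operatorname{supp}m$. By Lemma~\ref{lem:def} they determine $\widetilde M$. We shall show that $c_r$ lies in the span of the $\aw P_j$ with $m_j\ge r$. The dimensions of these spans add up to $\sum_jm_j$, so this proves \eqref{eq:goal}.

\subsection{Deformed R-matrices}
Let $N$ be simple. Apply the naturality of the universal R-matrix to $\widetilde W(\lambda)\supset W(\lambda)\to\widetilde M$. It shows that $\Runiv_{\widetilde M,N_z}$ multiplies the product of the top vectors by
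\begin{equation}\label{eq:atilde}
a_{\widetilde M,N}(z)=a_{M,N}(z)\Bigl(1+\epsilon\sum_{\alpha,r}\frac{c_{\alpha,r}}{r!}\,\partial^r\log a_{V(\alpha),N}(z)\Bigr).
\end{equation}
By Lemma~\ref{lem:generic} and Nakayama's lemma, this product of top vectors generates $\kk(z)\otimes\widetilde M\otimes N$ over $A\otimes\kk(z)\otimes\U$. Hence $a_{\widetilde M,N}^{-1}\Runiv_{\widetilde M,N_z}$ is rational.

\begin{lemma}\label{lem:ren}
For every simple module $N$ there is $g_N\in A((z))^\times$, with $g_N\equiv c_{M,N}$ modulo $\epsilon$, such that $g_N\Runiv_{\widetilde M,N_z}$ is rational and regular at $z=1$.
\end{lemma}

\begin{proof}
Start with $R=d_{M,N}\,a_{\widetilde M,N}^{-1}\Runiv_{\widetilde M,N_z}$, which is regular modulo $\epsilon$. Suppose that $R$ has a pole of order $k\ge1$ at $z=1$. Its leading coefficient is $A\otimes\U$-linear and vanishes modulo $\epsilon$. So it is $\epsilon$ times a morphism $M\otimes N\to N\otimes M$.

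Since $M$ is real, this morphism equals $\kappa\,\rr_{M,N}$ for some $\kappa\in\kk$, by Theorem~\ref{thm:KKKO}(i). Then $(1-\epsilon\kappa(z-1)^{-k})R$ has a pole of smaller order. We conclude by induction on $k$.
\end{proof}

\subsection{The bound from an exchange relation}

\begin{lemma}\label{lem:bound}
If $j$ satisfies \textup{(b)} in Theorem~\ref{thm:seed}, then $\omega(c_r,y_j)=0$ for all $r>m_j$.
\end{lemma}

\begin{proof}
Put $g=g_{P_j}g_{N_j}$. By Lemma~\ref{lem:ren}, the map $g\,\Runiv_{\widetilde M,(P_j\otimes N_j)_z}$ is rational and regular at $z=1$. It induces maps for the submodule $Q_j^-$ and for the quotient $Q_j^+$. Evaluating them on top vectors, we see that
\[
f_\pm=g\;a_{\widetilde M,Q_j^\pm}
\]
are $A$-valued rational functions which are regular at $z=1$. Let $\bar f_\pm$ be their reductions modulo $\epsilon$. Then
\[
2\zero_{z=1}\bar f_\pm=\Lambda(M,P_j)+\Lambda(M,N_j)-\Omega(m,\aw Q_j^\pm).
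\]

By Lemma~\ref{lem:head}(i) and (iv), we have $\Lambda(P_i,Q_j^+)=\Lambda(P_i,P_j)+\Lambda(P_i,N_j)$ for every $i$. Also $Q_j^+$ commutes with every $P_i$. Subadditivity now gives
\[
\Omega(m,\aw Q_j^+)=\sum_im_i\bigl(\Lambda(P_i,P_j)+\Lambda(P_i,N_j)\bigr)\ge\Lambda(M,P_j)+\Lambda(M,N_j).
\]
Since $\bar f_+$ is regular at $z=1$, it is therefore a unit there. It follows that $f=f_-/f_+$ is regular at $z=1$, and that its reduction $\bar f$ vanishes to order exactly $\omega(m,y_j)=m_j$.

Write $f=\bar f\,(1+\epsilon\,\theta)$. Then $\theta$ has a pole of order at most $m_j$ at $z=1$. On the other hand, \eqref{eq:atilde} gives
\[
\theta=-\sum_{\alpha,r}\frac{c_{\alpha,r}}{r!}\,\partial^r\log a_{\alpha,y_j}(z).
\]
By \eqref{eq:omega}, the rational function $a_{\alpha,y_j}$ has order $-\omega(\alpha,y_j)$ at $z=1$. So $\theta$ has the same polar part as
\[
\sum_r\frac{\omega(c_r,y_j)}{r!}\,\partial^r\log(z-1).
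\]
The function $\partial^r\log(z-1)$ has a pole of order exactly $r$. The lemma follows.
\end{proof}

\subsection{End of the proof}
Write $c_r=\sum_jc_{r,j}\aw P_j$. If $j$ satisfies (b), then $c_{r,j}=\omega(c_r,y_j)$. By Lemma~\ref{lem:bound} this vanishes unless $m_j\ge r$.

Let $c_r'$ be the part of the sum coming from the remaining indices $j$, which satisfy (a). It is the difference of $c_r$ and a combination of the $\aw P_j$ with $m_j\ge r$. So it is supported on $\operatorname{supp}m$. By Lemma~\ref{lem:lattice} it is a combination of the $\aw T_k$ with $k^-<a$.

For such a $k$, the module $T_k$ is the only one of the $T_l$ whose affine highest weight involves $S_k$. By the choice of the interval, $k\notin\operatorname{supp}m$. Hence $c_r'=0$. So $c_r$ lies in the span of the $\aw P_j$ with $m_j\ge r$. This proves \eqref{eq:goal} and Theorem~\ref{thm:real}. \qed

\end{document}
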